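\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.9cm,right=2.9cm,top=2.75cm,bottom=2.75cm]{geometry}

\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\theta}{\vartheta}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Antisymmetry of sign-changing minimizers]{On the antisymmetry of sign-changing \\ minimizers in the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $1<p<\infty$, any second Dirichlet eigenfunction of the $p$-Laplacian in the disk
is odd with respect to a diameter. The same holds, for every superlinear exponent, for any least energy
nodal solution of the Lane--Emden equation. In both problems the minimizer is unique up to the obvious invariances.
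\end{abstract}
\maketitle

\section{Introduction and main results}

Let $B$ be the unit disk of $\R^2$, let $1<p<\infty$ and write $u^\pm=\max\{\pm u,0\}$. On the constraint
$$
{\mathcal C}=\Big\{u\in W^{1,p}_0(B):\ \int_B (u^+)^p=\int_B(u^-)^p=1\Big\}
$$
we consider the minimization problem
\begin{equation}\label{minp}
\lambda_2=\inf_{u\in{\mathcal C}}\max\Big\{\int_B|Du^+|^p,\ \int_B|Du^-|^p\Big\}.
\end{equation}
Its value is the second eigenvalue of the $p$-Laplacian \cite{AT}. The \emph{second eigenfunctions}, that is, the nontrivial solutions of
\begin{equation}\label{eig}
-\Delta_pu=\lambda_2|u|^{p-2}u\quad\text{in $B$},\qquad u=0\quad\text{on $\partial B$},
\end{equation}
are the minimizers of \eqref{minp}, up to the normalization of $u^+$ and $u^-$.
For $2<q<\infty$ we also consider the superlinear problem
\begin{equation}\label{minq}
\inf_{u\in{\mathcal N}}\Big(\frac12\int_B|Du|^2-\frac1q\int_B|u|^q\Big),\qquad
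{\mathcal N}=\Big\{u\in H^1_0(B):\ \int_B|Du^\pm|^2=\int_B(u^\pm)^q>0\Big\}.
\end{equation}
Its minimizers are the \emph{least energy nodal solutions} of the Lane--Emden equation
\begin{equation}\label{LE}
-\Delta u=|u|^{q-2}u\quad\text{in $B$},\qquad u=0\quad\text{on $\partial B$}.
\end{equation}

The symmetry of nonnegative constrained minimizers is rather well understood. For a general class of quasi-linear functionals
it was studied, by means of polarizations, by {\sc Squassina} \cite{Sq}, who raised the question of what can be said for sign-changing solutions
and for several constraints. Problems \eqref{minp} and \eqref{minq} are the basic models for this question. They are invariant under
isometries of $B$ and under $u\mapsto -u$. In the linear case the minimizers are odd with respect to a diameter, and it is a long-standing
conjecture that this persists in the nonlinear case.

The available general methods give only an axis of even symmetry. This is so for the reflection method of {\sc Lopes} \cite{Lo} and {\sc Mari\c s} \cite{Ma},
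for polarization, by which {\sc Bartsch}, {\sc Weth} and {\sc Willem} \cite{BWW} proved that the minimizers of \eqref{minq} are foliated Schwarz symmetric,
and for the Morse index approach of {\sc Pacella} and {\sc Weth} \cite{PW}; see the survey \cite{We}. None of them compares the shape of $u^+$ with that of $u^-$.

For \eqref{eig}, even the fact that second eigenfunctions are not radial was first obtained with the aid of a computer, by {\sc Benedikt}, {\sc Dr\'abek} and {\sc Girg} \cite{BDG}.
An analytic proof, valid in every dimension, is due to {\sc Anoop}, {\sc Dr\'abek} and {\sc Sasi} \cite{ADS}, and {\sc Bobkov} and {\sc Kolonitskii} \cite{BK} showed that the
nodal set reaches the boundary. For numerical evidence that it is a diameter, see \cite{Ho}.
For \eqref{LE}, nonradiality is due to {\sc Aftalion} and {\sc Pacella} \cite{AP}. Oddness and uniqueness were proved for $q$ close to $2$
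by {\sc Grumiau} and {\sc Troestler} \cite{GT}, following \cite{BBGV}. Very recently {\sc Chen}, {\sc Li} and {\sc Zhao} \cite{CLZ} obtained symmetry and uniqueness of
low energy nodal solutions in the disk for $q$ sufficiently large. To our knowledge, oddness has been established only in such asymptotic regimes.

We settle both questions in the disk for all exponents. Set
$$
H=\{x\in B:x_1>0\},\qquad B^+=\{x\in B:x_2>0\},\qquad \sigma(x_1,x_2)=(-x_1,x_2),
$$
and denote by $\lambda_1(\Omega)$ the first Dirichlet eigenvalue of the $p$-Laplacian in a domain $\Omega$.

\begin{theorem}\label{thmA}
Let $1<p<\infty$ and let $u$ be any second eigenfunction. Then, after a rotation, $u\circ\sigma=-u$ and $u>0$ in $H$.
In particular $\lambda_2=\lambda_1(H)$, and $u$ is unique up to rotations and scalar multiples.
\end{theorem}

\begin{theorem}\label{thmB}
Let $2<q<\infty$ and let $u$ be any least energy nodal solution of \eqref{LE}. Then, after a rotation, $u\circ\sigma=-u$ and $u>0$ in $H$.
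Moreover, $u$ is unique up to rotations.
\end{theorem}

In both proofs we place the axis of $u$ along $x_1$ and compare $u$ with the second minimizer $v=-u\circ\sigma$, through the nodal domains of $w=u-v$.
The conservation law associated with rotations forces each of these domains to meet the axis (Lemma~\ref{torque}).
The one associated with translations forces the normal derivative of $w$ to change sign on $\partial B$, unless $w\equiv 0$.
By planar topology, some nodal domain of $w$ must then lie in $H$. For \eqref{eig} this contradicts minimality. The degeneracy of the equation
is handled through a unique continuation property for pairs of second eigenfunctions (Lemma~\ref{ucp}).

For \eqref{LE} such a nodal domain cannot be ruled out directly. We first show that $w$ has exactly three nodal domains, by the Morse index if $q>3$
and by an isoperimetric count in the spirit of {\sc Pleijel} \cite{Pl} if $q\leq 3$. It follows that one nodal domain of $u$ contains $H$ and is star-shaped.
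By minimality it carries at most half of the energy, while by the Pohozaev identity it carries more than half.

\begin{remark}\rm
{\sc Audoux}, {\sc Bobkov} and {\sc Parini} \cite{ABP} proved that the eigenvalues of the disk defined by the Krasnosel'ski\u\i\ genus satisfy
$\lambda_2\leq\lambda_3\leq\lambda_1(H)$. Hence Theorem~\ref{thmA} gives $\lambda_2=\lambda_3$ for every $p$.
\end{remark}

\begin{remark}\rm
Our arguments are two-dimensional. They do not cover balls of $\R^N$ with $N\geq3$, where we cannot exclude ring-shaped nodal domains of $w$ which avoid the axis.
Nor do they cover the equation $-\Delta_pu=|u|^{q-2}u$ with $q>p\neq2$.
\end{remark}

\section{Preliminary facts}

We use polar coordinates $(r,\theta)$, so that $u_\theta=x^\perp\cdot Du$ with $x^\perp=(-x_2,x_1)$. A \emph{nodal domain} of a continuous
function $u$ is a connected component of $\{x\in B:u(x)\neq0\}$. The characteristic function of a set $E$ is $\chi_E$.
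We often use that, for an open set $\Omega$, the points with an interior tangent ball are dense in $\partial\Omega$.

\subsection{Polarization and foliated Schwarz symmetry}
Let $\Pi$ be a half-plane with $0\in\partial\Pi$ and let $x_\Pi$ be the reflection of $x$ in $\partial\Pi$. The polarization $u^\Pi$ equals
$\max\{u(x),u(x_\Pi)\}$ on $\Pi$ and $\min\{u(x),u(x_\Pi)\}$ elsewhere. It preserves $W^{1,p}_0(B)$ and the integrals of $(u^\pm)^p$ and $|Du^\pm|^p$.
We call $u$ \emph{oriented} if $u(r,\theta)$ is even in $\theta$ and nonincreasing for $\theta\in[0,\pi]$.
Thus $u$ is foliated Schwarz symmetric exactly when one of its rotations is oriented. The next criterion is due to {\sc Brock} \cite{Br}; see also \cite{We}.

\begin{proposition}\label{brock}
Let $u\in C(\bar B)$. Suppose that, for every such $\Pi$, the function $u(x)-u(x_\Pi)$ does not change sign in $B\cap\Pi$. Then a rotation of $u$ is oriented.
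\end{proposition}

With an oriented $u\in C^1(\bar B)$ vanishing on $\partial B$ we always associate
\begin{equation}\label{vw}
\begin{gathered}
v=-u\circ\sigma,\qquad w=u-v,\\
b(\theta)=-u_r(1,\theta),\qquad \beta(\theta)=-w_r(1,\theta)=b(\theta)+b(\pi-\theta).
\end{gathered}
\end{equation}
Then $v$ is oriented, $u+v\geq0$ in $\bar H$, $w$ is even in both $x_1$ and $x_2$, and $b$ is nonincreasing on $[0,\pi]$.
Replacing $u$ by $v$ changes $w$ into $-w$. If $\beta(\theta)\neq0$, the points $(r,\theta)$ with $r$ close to $1$ lie in a single
nodal domain of $w$, which we call \emph{adjacent} to $\theta$.

\begin{lemma}\label{planar}
Assume that every nodal domain of $w$ meets $\{x_2=0\}$. If $0<\theta_1<\theta_2<\pi/2$ and $\beta(\theta_1)\beta(\theta_2)<0$,
then the nodal domain adjacent to $\theta_1$ is contained in $H$.
\end{lemma}
\begin{proof}
Suppose that it meets $\{x_1=0\}$. The map $x\mapsto(|x_1|,|x_2|)$ preserves $w$. So the closed quarter disk $\overline{H\cap B^+}$ contains
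a path from $(1,\theta_1)$ to its vertical side and a path from $(1,\theta_2)$ to its horizontal side, along which $w$ has strictly opposite signs except at the initial points.
These paths are disjoint although their endpoints alternate on the boundary, which is impossible.
\end{proof}

\subsection{Conservation laws}
In this subsection $p,q>1$, $\lambda>0$, $f(s)=\lambda|s|^{q-2}s$ and $F(s)=\lambda|s|^q/q$. By a solution we mean a weak solution $u\in C^1(\bar B)$ of
\begin{equation}\label{gen}
-\Delta_pu=f(u)\quad\text{in $B$},\qquad u=0\quad\text{on $\partial B$}.
\end{equation}
Put $j(\xi)=|\xi|^p/p$ and $a(\xi)=|\xi|^{p-2}\xi$. We need the Pucci--Serrin identity, in the form proved for $C^1$ solutions by
{\sc Degiovanni}, {\sc Musesti} and {\sc Squassina} \cite{DMS}.

\begin{proposition}\label{PS}
For every solution $u$ and every $X\in C^1(\bar B,\R^2)$,
$$
\int_B\big(j(Du)-F(u)\big)\dv X-\int_B a(Du)\cdot(DX\,Du)=-\frac{p-1}{p}\int_{\partial B}|Du|^p\,X\cdot x .
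$$
\end{proposition}

For an oriented solution, the choice $X=(1,0)$ gives
\begin{equation}\label{force}
\int_0^{\pi/2}\big(|b(\theta)|^p-|b(\pi-\theta)|^p\big)\cos\theta\,d\theta=0 .
\end{equation}
Rotations give the following comparison lemma, which does not require uniform ellipticity.

\begin{lemma}\label{torque}
Let $u,v$ be any two solutions and let $\Omega$ be a nodal domain of $u-v$ in which $u_\theta\leq0$ and $v_\theta\leq0$. If $x_0\in B\cap\partial\Omega$ and
$Du(x_0)\neq Dv(x_0)$, then $u_\theta(x_0)=v_\theta(x_0)=0$.
\end{lemma}
\begin{proof}
Set $Y_u=(j(Du)-F(u))x^\perp-u_\theta\,a(Du)$. Proposition~\ref{PS} with $X=\eta x^\perp$ gives $\int_BY_u\cdot D\eta=0$ for $\eta\in C^1(\bar B)$,
and hence for Lipschitz $\eta$. The Weierstrass function $E(\xi,\zeta)=j(\zeta)-j(\xi)-a(\xi)\cdot(\zeta-\xi)$ is positive for $\xi\neq\zeta$.
With $z=u-v$, a direct computation shows that
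$$
(Y_u-Y_v)\cdot Dz=-u_\theta E(Du,Dv)-v_\theta E(Dv,Du)-(F(u)-F(v))z_\theta .
$$
We may assume $z>0$ in $\Omega$. Choose $\eta=\min\{z/\eps,1\}\chi_\Omega$ and set $\Omega_\eps=\Omega\cap\{z<\eps\}$. Then
$$
\frac1\eps\int_{\Omega_\eps}\big(|u_\theta|E(Du,Dv)+|v_\theta|E(Dv,Du)\big)=\frac1\eps\int_{\Omega_\eps}(F(u)-F(v))z_\theta\leq C|\Omega_\eps|\to0
$$
as $\eps\to0$. Since $Dz(x_0)\neq0$, the set $\Omega$ coincides with $\{z>0\}$ in a small neighborhood of $x_0$, and the part of $\Omega_\eps$ in that neighborhood
has measure at least $c\eps$ with $c>0$. Therefore the continuous integrand on the left vanishes at $x_0$.
\end{proof}

The next lemma rests on the following planar unique continuation principle \cite{Al}. If $M$ is a bounded, measurable, uniformly elliptic matrix
and $V\in L^s$ for some $s>1$, then a weak solution of $-\dv(MDz)=Vz$ in a planar domain which vanishes on a nonempty open set vanishes identically.

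\begin{lemma}\label{cauchy}
If two solutions $u,v$ satisfy $Du=Dv\neq0$ on an open arc of $\partial B$, then $u=v$ near that arc.
\end{lemma}
\begin{proof}
Near a point of the arc, $u$ and $v$ have the same sign and their moduli are comparable with $1-r$. Hence $z=u-v$ solves $-\dv(MDz)=Vz$ there, where
$M=\int_0^1Da(Dv+tDz)\,dt$ is uniformly elliptic and $|V|\leq C(1-r)^{q-2}$. Thus $V\in L^s$ for some $s>1$.
Since $z$ and $Dz$ vanish on the arc, the extension of $z$ by zero solves such an equation in a full neighborhood of the point, and so it vanishes.
\end{proof}

\subsection{Second eigenfunctions}
Let ${\mathcal R}(u)=\int_B|Du|^p/\int_B|u|^p$. Eigenfunctions belong to $C^1(\bar B)$ \cite{Lie}. The strong maximum principle and the Hopf lemma hold for
nonnegative $p$-superharmonic functions \cite{Va}, and the first eigenvalue of any bounded domain is simple \cite{Lq}.

\begin{proposition}\label{known}
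The following facts hold.
\begin{itemize}
\item[{\rm (i)}] If $\phi\in W^{1,p}_0(B)$, $\phi^\pm\not\equiv0$ and ${\mathcal R}(\phi^\pm)\leq\lambda_2$, then $s\phi^+-t\phi^-$ is a second eigenfunction for some $s,t>0$.
In particular ${\mathcal R}(\phi^\pm)=\lambda_2$.
\item[{\rm (ii)}] If $u$ is a second eigenfunction, then $\{u>0\}$ and $\{u<0\}$ are nonempty and connected, and neither is compactly contained in $B$.
\end{itemize}
\end{proposition}
\begin{proof}
By \cite{AT}, $\lambda_2$ is the minimax level of ${\mathcal R}$ over the compact symmetric subsets of genus at least two of the unit sphere of $L^p$.
The unit circle in the span of $\phi^+$ and $\phi^-$ is an optimal set. By the deformation lemma it contains a critical point at level $\lambda_2$, which must change sign. This is (i).

Connectedness in (ii) is proved in \cite{CFG}. Proposition~\ref{PS} with $X=x$ shows that $Du\not\equiv0$ on $\partial B$.
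If one nodal domain were compactly contained in $B$, the strong maximum principle would then give $u\neq0$ in an annulus $\{1-\eps<r<1\}$.
But by \cite{BK} the closure of $\{x\in B:u(x)=0\}$ meets $\partial B$.
\end{proof}

The weighted Hessian estimate in the next proof is of the type introduced by {\sc Damascelli} and {\sc Sciunzi} \cite{DS}, who proved the analogous connectedness
result for positive solutions in smooth domains.

\begin{lemma}\label{conn}
Let $u$ be a second eigenfunction. Then $G^\pm(u)=\{\pm u>0,\ Du\neq0\}$ is connected and dense in $\{\pm u>0\}$, and $u$ is real analytic in it.
\end{lemma}
\begin{proof}
Let $A=\{u>0\}$, $G=G^+(u)$ and $f(s)=\lambda_2s^{p-1}$. In $G$ the equation is nondegenerate and analytic, so $u$ is analytic. The set $G$ is dense in $A$, since positive constants are not solutions.

We claim that $u\in W^{2,1}_{\rm loc}(A)$. Recall that $a(Du)\in W^{1,2}_{\rm loc}(B)$ by \cite{CM}. Write $u_i=D_iu$ and $T_\delta(s)={\rm sign}(s)(|s|-\delta)^+$.
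For $0\leq\varphi\in C_c^\infty(A)$, the function $\varphi T_\delta(u_i)$ has compact support in $G$. Testing the differentiated equation
$-\dv D_i(a(Du))=f'(u)u_i$ with it, we find
$$
\min\{1,p-1\}\int_{\{|u_i|>\delta\}}\varphi|Du|^{p-2}|Du_i|^2\leq\int_A|u_i|\,|D_i(a(Du))|\,|D\varphi|+\int_A\varphi f'(u)u_i^2<\infty .
$$
Letting $\delta\to0$, we get $|Du|^{p-2}|D^2u|^2\in L^1(G\cap K)$ for every compact $K\subset A$.
On $G\cap K$ the equation gives $0<c\leq f(u)\leq C|Du|^{p-2}|D^2u|$, so that $|D^2u|\in L^1(G\cap K)$.
Hence $T_\delta(u_i)$ converges to $u_i$ in $W^{1,1}_{\rm loc}(A)$, and the claim follows.
By the Morse--Sard theorem for planar $W^{2,1}$ functions \cite{BKK}, almost every $t>0$ is a regular value of $u$.

By Proposition~\ref{known}(ii), a Jordan curve $J\subset A$ encloses no point of $\{u<0\}$. So $u$ is $p$-superharmonic inside $J$, and $u\geq\min_Ju$ there.
Consequently, for a regular value $t>0$, the boundary of each component of $\{u>t\}$ is a single Jordan curve, contained in $G$.

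Moreover $\inf_Uu=0$ for every component $U$ of $G$. Otherwise $\bar U\subset A$ and $Du=0$ on $\partial U$. Then $a(Du)\chi_U$ is a compactly supported $W^{1,2}$ field,
and $0=-\int_U\dv a(Du)=\int_Uf(u)>0$.

Finally, given $x,y\in G$, take a regular value $t>0$ so small that $x$ and $y$ lie in the same component of $\{u>t\}$. Its boundary curve meets the
component of $G$ containing $x$ and the one containing $y$. These components therefore coincide.
\end{proof}

\begin{lemma}\label{ucp}
Let $u$ be a second eigenfunction and let $U\subset\{u\neq0\}$ be open and nonempty.
\begin{itemize}
\item[{\rm (i)}] If a second eigenfunction $z$ equals $u$ in $U$, then $z=u$ in $B$.
\item[{\rm (ii)}] If $\phi$ is as in Proposition~{\rm\ref{known}(i)} and $\phi=u$ in $U$, then $\phi^\pm=c_\pm u^\pm$ for some $c_\pm>0$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume $U\subset A=\{u>0\}$. The points of $G^+(u)$ near which $z=u$ form a nonempty open set. It is relatively closed, since its limit points in $G^+(u)$ also belong to $G^+(z)$,
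so that both functions are analytic near them. By Lemma~\ref{conn}, $z=u$ and $Dz=Du$ on $\bar A$. Hence $A$ is a nodal domain of $z$, and $z^+=u^+$.

By the Hopf lemma there is $x_0\in B\cap\partial A$ with $Du(x_0)=Dz(x_0)\neq0$. So $\{u<0\}$ and $\{z<0\}$ intersect, and their union $\Omega$ is a domain disjoint from $A$ with
$\lambda_1(\Omega)\leq\lambda_2$. Let $\psi>0$ be its first eigenfunction. Proposition~\ref{known}(i), applied to $u^+-\psi$, gives $\lambda_1(\Omega)=\lambda_2$.
Thus $u^-$ and $z^-$ are both first eigenfunctions of $\Omega$. They are proportional, and equal because $Du(x_0)=Dz(x_0)\neq 0$. This proves (i).
Assertion (ii) follows from (i) and Proposition~\ref{known}(i).
\end{proof}

\section{Proof of Theorem~\ref{thmA}}

Fix a second eigenfunction $u$. The argument has four steps.

\vskip4pt\noindent
{\bf Step I (angular monotonicity).}
Suppose that $u(x)>u(x_\Pi)$ at some $x\in B\cap\Pi$. Then $u^\Pi=u$ near $x$ and near $x_\Pi$, and $u\neq0$ at one of these two points.
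Lemma~\ref{ucp}(ii) gives $(u^\Pi)^\pm=c_\pm u^\pm$, and $c_\pm=1$ because the norms are preserved. So $u^\Pi=u$.
By Proposition~\ref{brock} we may assume that $u$ is oriented, and we use the notation \eqref{vw}. We claim that
\begin{equation}\label{strict}
u_\theta<0\quad\text{in $G^\pm(u)\cap B^+$}.
\end{equation}
In this set $u_\theta\leq0$ solves a locally uniformly elliptic linear equation. If it vanished at a point, it would vanish nearby, and then in all of $\{\pm u>0\}$ by Lemma~\ref{conn}.
That nodal domain would be a union of circles centered at the origin, with radii accumulating at $1$. The other one would then be compactly contained in $B$,
against Proposition~\ref{known}(ii). Of course \eqref{strict} holds for $v$ as well.

From now on we assume, for a contradiction, that $w\not\equiv0$.

\vskip4pt\noindent
{\bf Step II (no nodal domain of $\boldsymbol w$ lies in $\boldsymbol H$).}
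The odd extension of a first eigenfunction of $H$ is a sign-changing eigenfunction of $B$, so $\lambda_2\leq\lambda_1(H)$.
If $\{u>0\}\subset H$, then $u^+$ is a first eigenfunction of $H$, and its odd extension equals $u$ by Lemma~\ref{ucp}(i). This means $w\equiv0$. The same applies to $v$, and therefore
\begin{equation}\label{notin}
\{u>0\}\not\subset H,\qquad\{v>0\}\not\subset H.
\end{equation}
Let $\Omega\subset H$ be a nodal domain of $w$. Exchanging $u$ and $v$ if necessary, we have $u>v$ in $\Omega$.
On $\partial\Omega$ we have $2v=u+v\geq0$. The set $\{v<0\}$ is connected and, since $v$ is oriented, it is not contained in $H$. So it does not meet $\Omega$, and $u>v\geq0$ in $\Omega$.

We interchange the two functions in $\Omega$, setting
$$
\phi=u-w\chi_\Omega,\qquad\psi=v+w\chi_\Omega .
$$
Then $\phi^-=u^-$, $\psi^-=v^-$, and $\phi^+,\psi^+\not\equiv0$ by \eqref{notin}. With $N(z)=\int_B(|Dz|^p-\lambda_2|z|^p)$ we have
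$$
N(\phi^+)+N(\psi^+)=N(u^+)+N(v^+)=0 .
$$
If $N(\phi^+)\leq0$, Lemma~\ref{ucp}(ii) gives $\phi^+=cu^+$, and $c=1$ by \eqref{notin}. This is false in $\Omega$.
If $N(\psi^+)\leq0$ we obtain in the same way $\psi^+=v^+$, which is also false.

\vskip4pt\noindent
{\bf Step III (every nodal domain of $\boldsymbol w$ meets the axis).}
Suppose that a nodal domain $\Omega$ of $w$ does not meet $\{x_2=0\}$. By symmetry we may take $\Omega\subset B^+$.
By Lemma~\ref{conn}, and up to exchanging $u$ and $v$, it meets one of the two sets $G^\pm(u)$, which we call $G$.
Since $G$ is connected and symmetric in $x_2$, it meets $\partial\Omega$. Choose $x_0\in G\cap\partial\Omega$ at which $\Omega$ has an interior tangent ball.

We have $Dw(x_0)\neq0$. Otherwise $Dv(x_0)=Du(x_0)\neq0$ and $v(x_0)=u(x_0)\neq0$, so that near $x_0$ the function $w$ solves a uniformly elliptic linear equation with smooth coefficients, and the Hopf lemma is violated.
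If $x_0$ were on $\{x_2=0\}$, then $Dw(x_0)$ would be horizontal and $\Omega$ would contain points of that line.
So $x_0\in G\cap B^+$, and $u_\theta(x_0)<0$ by \eqref{strict}. This contradicts Lemma~\ref{torque}.

\vskip4pt\noindent
{\bf Step IV (conclusion).}
By Steps II and III and Lemma~\ref{planar}, $\beta$ does not change sign in $(0,\pi/2)$. In that interval
\begin{equation}\label{fact}
b(\theta)^2-b(\pi-\theta)^2=\beta(\theta)\big(b(\theta)-b(\pi-\theta)\big),\qquad b(\theta)-b(\pi-\theta)\geq0 .
\end{equation}
Thus the integrand in \eqref{force} has one sign, and $|b(\theta)|=|b(\pi-\theta)|$ for all $\theta$.

The function $b$ is not constant. Indeed, we have seen that $b\not\equiv0$, and a nonzero constant is excluded by Proposition~\ref{known}(ii).
Hence $b(\theta)>b(\pi-\theta)$ for $\theta$ near $0$, which forces $b(\theta)=-b(\pi-\theta)>0$ there.
So $Du=Dv\neq0$ on an arc of $\partial B$. Lemmas~\ref{cauchy} and \ref{ucp}(i) now give $u=v$, a contradiction.

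Therefore $u\circ\sigma=-u$, and $2u=u+v\geq0$ in $H$. Since $\lambda_1(H)\leq{\mathcal R}(u^+)=\lambda_2\leq\lambda_1(H)$, the function $u^+$ is a first eigenfunction of $H$.
It is positive in $H$ and unique up to a factor. \qed

\section{Proof of Theorem~\ref{thmB}}

Let $f(s)=|s|^{q-2}s$ and let $u$ be a minimizer of \eqref{minq}. Equivalently, $u$ minimizes $\int_B|u|^q$ on ${\mathcal N}$.
It is known that $u$ solves \eqref{LE}, has exactly two nodal domains and has Morse index two \cite{CCN,BW}. The last property means that the form
$$
Q_u(\phi)=\int_B|D\phi|^2-\int_Bf'(u)\phi^2,\qquad\phi\in H^1_0(B),
$$
is negative definite on a subspace of dimension two, and on none of dimension three. Moreover $u\in C^3(\bar B)$ is foliated Schwarz symmetric \cite{BWW} and not radial \cite{AP}.
We take $u$ oriented and use the notation \eqref{vw}. The strong maximum principle and the Hopf lemma, applied to $u_\theta$, give
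\begin{equation}\label{strict2}
u_\theta<0\quad\text{in $B^+$},\qquad b'<0\quad\text{in $(0,\pi)$}.
\end{equation}
The function $w$ solves
\begin{equation}\label{eqw}
-\Delta w=Vw,\qquad V=\int_0^1f'(v+tw)\,dt .
\end{equation}
The difference of any two solutions of \eqref{LE} solves an equation of this kind. By the strong maximum principle and unique continuation, it has the following property.
\begin{itemize}
\item[(Z)] \emph{If it does not vanish identically, it takes both signs near each of its zeros in $B$.}
\end{itemize}
In Steps I--V we assume that $w\not\equiv0$ and reach a contradiction.

\vskip4pt\noindent
{\bf Step I (central and lateral domains).}
Every nodal domain of $w$ meets $\{x_2=0\}$. Indeed, if one lay in $B^+$, the Hopf lemma would give a point of its boundary, inside $B$, where $Dw\neq0$.
As in Step III of the previous section, this point would belong to $B^+$, against Lemma~\ref{torque} and \eqref{strict2}.

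Hence every nodal domain $\Omega$ is symmetric in $x_2$. We call it \emph{central} if it meets $\{x_1=0\}$, in which case $\sigma\Omega=\Omega$, and \emph{lateral} otherwise.
Lateral domains come in pairs $\Omega,\sigma\Omega$. We shall use the following observation.
\begin{itemize}
\item[(J)] \emph{A connected open set which is symmetric in both axes contains a Jordan curve around the origin.}
\end{itemize}
This is clear if the set contains the origin. Otherwise one reflects a simple arc which joins the two axes within a quadrant.

By \eqref{strict2}, Lemma~\ref{cauchy} and (Z), we have $\beta\not\equiv0$. By \eqref{force}, \eqref{fact} and \eqref{strict2}, $\beta$ changes sign in $(0,\pi/2)$.
So Lemma~\ref{planar} provides a lateral domain $\Omega'\subset H$ which is adjacent to some angle.

\vskip4pt\noindent
{\bf Step II (counting the nodal domains).}
We claim that the nodal domains of $w$ form at most two classes, when each $\Omega$ is identified with $\sigma\Omega$. Suppose that there are three.

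\smallskip
\emph{The case $q>3$.} Here $f'$ is strictly convex, and we use this as in \cite{PW}. For a nodal domain $\Omega$, the function $\phi=w\chi_{\Omega\cup\sigma\Omega}$ is even in $x_1$.
Since $f'(u)\circ\sigma=f'(v)$, equation \eqref{eqw} yields
$$
Q_u(\phi)=\int_B\Big(V-\frac{f'(u)+f'(v)}2\Big)\phi^2<0 .
$$
Three classes give three such functions, living on disjoint sets. This contradicts the value of the Morse index.

\smallskip
\emph{The case $2<q\leq3$.} Let $\tau=q/(q-2)$, so that $1/\tau+2/q=1$, and define
$$
S(\Omega)=\inf_{\phi\in H^1_0(\Omega)\setminus\{0\}}\frac{\|D\phi\|_{L^2}^2}{\|\phi\|_{L^q}^2},\qquad
\kappa=\pi^{2/q}S(B),\qquad M(E)=\|V\|_{L^\tau(E)}|E|^{2/q}.
$$
By H\"older's inequality, $M$ is superadditive on disjoint sets. For a nodal domain $\Omega$, Schwarz symmetrization and \eqref{eqw} give
\begin{equation}\label{FK}
\kappa|\Omega|^{-2/q}\|w\|_{L^q(\Omega)}^2\leq\int_\Omega|Dw|^2\leq\|V\|_{L^\tau(\Omega)}\|w\|^2_{L^q(\Omega)},
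\end{equation}
that is, $M(\Omega)\geq\kappa$. Let us prove that
\begin{equation}\label{five}
M(B)<5\kappa .
\end{equation}
We use conformal transplantation, as in \cite{PSz}. In complex notation, the map
$$
\zeta\mapsto\frac{(2\zeta-1)(2+\zeta)}{(2-\zeta)(2\zeta+1)}
$$
sends $H$ conformally onto $B$. It vanishes at $1/2$, where its derivative is $5/3$. Let $\Phi$ be its inverse.
Since $|\Phi'|^2$ is subharmonic, every radial $\phi\in H^1_0(B)$ satisfies
$$
\int_H|\phi\circ\Phi^{-1}|^q=\int_B|\phi|^q|\Phi'|^2\geq\frac9{25}\int_B|\phi|^q .
$$
The Dirichlet integral is unchanged, so $S(H)\leq(25/9)^{2/q}S(B)$. Testing \eqref{minq} with odd extensions of nonnegative functions in $H^1_0(H)$ gives $\|u\|_{L^q(B)}^q\leq2S(H)^\tau$.
Minkowski's inequality gives $\|V\|_{L^\tau(B)}\leq(q-1)\|u\|_{L^q(B)}^{q-2}$. Altogether,
$$
M(B)\leq\pi^{2/q}(q-1)2^{1-2/q}S(H)\leq2(q-1)\Big(\frac{25}{18}\Big)^{2/q}\kappa .
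$$
The coefficient of $\kappa$ is increasing in $q\in[2,3]$. At $q=3$ its cube is $64\cdot625/324<125$. This proves \eqref{five}.

Thus $w$ has at most four nodal domains. As there are three classes, these are $\Omega'$, $\sigma\Omega'$ and two central domains $\Omega_1,\Omega_2$.
We label the latter so that $\sup_{\Omega_1}|x|\leq\sup_{\Omega_2}|x|$. To contradict \eqref{five} it suffices to show that
\begin{equation}\label{three}
M(\Omega_1\cup\Omega_2)\geq3\kappa .
\end{equation}
If $|\Omega_2|\geq8|\Omega_1|$, then $M(\Omega_1\cup\Omega_2)\geq9^{2/q}M(\Omega_1)\geq3\kappa$. Assume then $|\Omega_2|<8|\Omega_1|$.
Let $t>0$ be a regular value of $|w|$, let $E_t=\Omega_2\cap\{|w|>t\}$, and let $K$ be a component of $E_t$. We denote perimeter by $P$.

If $K\neq-K$, the isoperimetric inequality gives $P(K\cup(-K))^2\geq8\pi|K\cup(-K)|$.
If $K=-K$, then $K$ meets both axes and so is symmetric in both. By (J) there are Jordan curves around the origin in $K$ and in $\Omega_1$, and they are nested.
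The one in $\Omega_1$ is the inner one, for otherwise it would enclose $\Omega_2$, against our labeling. So $\Omega_1$ lies in a hole of $K$.
Applying the isoperimetric inequality to the outer boundary of $K$ and to the boundary of this hole, we get
$$
P(K)\geq\sqrt{4\pi}\Big(\sqrt{|K|+|\Omega_1|}+\sqrt{|\Omega_1|}\Big)\geq\sqrt{4\pi|K|}\Big(\sqrt{9/8}+\sqrt{1/8}\Big)=\sqrt{8\pi|K|}.
$$
Summing over the components, $P(E_t)^2\geq8\pi|E_t|$ for almost every $t>0$. This is twice the usual isoperimetric constant.
The coarea proof of the P\'olya--Szeg\H{o} inequality then shows that the first inequality in \eqref{FK} holds on $\Omega_2$ with $2\kappa$ in place of $\kappa$.
Hence $M(\Omega_2)\geq2\kappa$, which gives \eqref{three} and proves the claim.

\vskip4pt\noindent
{\bf Step III (the resulting configuration).}
Since $w$ changes sign, there is exactly one class besides that of $\Omega'$, and it has the opposite sign.
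It consists of a central domain $\Omega_0$. Otherwise $w$ would vanish on $\{x_1=0\}$, where also $D_1w=0$, and unique continuation would give $w\equiv0$.
Exchanging $u$ and $v$ if necessary, we have
\begin{equation}\label{config}
\{w>0\}=\Omega_0,\qquad\{w<0\}=\Omega'\cup\sigma\Omega' .
\end{equation}
On $\{x_1=0\}$ we have $2u=w\geq0$, so $u>0$ in $H$ by \eqref{strict2}. Thus $u^-\circ\sigma-u^-\in{\mathcal N}$, and minimality gives
\begin{equation}\label{less}
\int_B(u^+)^q\leq\int_B(u^-)^q .
\end{equation}
By (J), $\Omega_0$ contains a Jordan curve around the origin. The domains $\Omega'$ and $\sigma\Omega'$ reach $\partial B$, so they lie outside this curve. By (Z) we get $2u(0)=w(0)>0$.
The connected set $\{u<0\}$ contains $\sigma\Omega'$. Hence there is $r_0\in(0,1)$ such that
$$
\{r\in(0,1):u(r,\pi)<0\}=(r_0,1).
$$

By Lemma~\ref{planar} and \eqref{config}, there is $\theta_*\in(0,\pi/2)$ with $\beta\leq0$ in $[0,\theta_*]$ and $\beta\geq0$ in $[\theta_*,\pi/2]$.
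Then \eqref{force} and \eqref{fact} yield
$$
\int_0^{\pi/2}\big(b(\theta)^2-b(\pi-\theta)^2\big)d\theta=\int_0^{\pi/2}\big(b(\theta)^2-b(\pi-\theta)^2\big)\Big(1-\frac{\cos\theta}{\cos\theta_*}\Big)d\theta>0 .
$$
Since $b\geq0$ in $[0,\pi/2]$, it follows that
\begin{equation}\label{arc}
\int_0^\pi(b^+)^2\,d\theta>\int_0^\pi(b^-)^2\,d\theta .
\end{equation}

\vskip4pt\noindent
{\bf Step IV (monotonicity of the nodal line).}
For $0<r<1$ and $u(r,\pi)\leq t\leq u(r,0)$, define $\Theta(r,t)\in[0,\pi]$ by $u(r,\Theta(r,t))=t$. By \eqref{strict2}, $\Theta$ is continuous, and it is $C^1$ where $0<\Theta<\pi$.
We claim that $\Theta(\cdot,0)$ is nonincreasing in $(r_0,1)$. Set $m(r)=\min\{u(r,0),-u(r,\pi)\}$ and
$$
{\mathcal T}=\{(r,t):r_0\leq r<1,\ 0\leq t\leq m(r)\},\qquad h(r,t)=\Theta(r,t)+\Theta(r,-t)-\pi .
$$
Note that $m(r_0)=0$ and $h(r_0,0)=\pi$. Also, $h(r,t)<0$ if and only if $w(r,\Theta(r,t))<0$, and for $t\geq0$ this forces $\Theta(r,t)<\pi/2$.
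Since $0<u<v$ in $\Omega'$, the set ${\mathcal T}\cap\{h<0\}$ is the image of $\Omega'$ under $x\mapsto(|x|,u(x))$. In particular it is connected, and it contains points with $r$ arbitrarily close to $1$.

For $0\leq s<\pi$ let
$$
v_s(r,\theta)=-u(r,\pi+s-\theta),\qquad w_s=u-v_s .
$$
The function $v_s$ solves \eqref{LE}, and $w_s(0)=2u(0)>0$.

If the claim fails, there are $r_0<r_1<r_2<1$ and $s$ with $h(r_1,0)<s<h(r_2,0)$. Since $u>0$ in $H$, we have $h(\cdot,0)\geq0$, so $0<s<\pi$. We prove two assertions.

\smallskip
(a) \emph{The component $K$ of ${\mathcal T}\cap\{h<s\}$ containing $(r_1,0)$ has points with $r$ arbitrarily close to $1$.}

Suppose not. Then $K$ does not meet $\{h<0\}$, its closure is a compact subset of ${\mathcal T}$, and $h=s$ on its relative boundary.
So $h$ attains its minimum $\mu\in[0,s)$ over $K$ at a point $(\bar r,\bar t)\in K$. This is a local minimum of $h$ in ${\mathcal T}$, and $\bar r>r_0$. There are three cases.

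If $\bar t<m(\bar r)$, then $h\geq\mu$ in a full neighborhood of $(\bar r,\bar t)$, because $h$ is even in $t$. This means that $w_\mu\geq0$ near its zero $(\bar r,\Theta(\bar r,\bar t))$, against (Z).

If $\bar t=u(\bar r,0)$, then $\Theta(\bar r,\bar t)=0$. Since $\mu\geq0$, we get $\Theta(\bar r,-\bar t)=\pi$, that is, $w(\bar r,0)=0$.
By (Z), points of $\Omega'$ accumulate at this zero of $w$. Hence points of ${\mathcal T}\cap\{h<0\}$ accumulate at $(\bar r,\bar t)$, a contradiction.

If $\bar t=-u(\bar r,\pi)<u(\bar r,0)$, then $0<\Theta(\bar r,\bar t)<\pi$ and $\Theta(\bar r,-\bar t)=\pi$. Since $u_\theta(\bar r,\pi)=0$,
$$
h_t(\bar r,t)=\frac1{u_\theta(\bar r,\Theta(\bar r,t))}-\frac1{u_\theta(\bar r,\Theta(\bar r,-t))}\to+\infty\qquad\text{as $t\uparrow\bar t$},
$$
so $(\bar r,\bar t)$ is not a local minimum. This proves (a).

\smallskip
(b) \emph{There is a path in ${\mathcal T}\cap\{h>s\}$ from $(r_2,0)$ to the graph of $m$.}

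Let $\gamma=(\pi+s)/2$. The function $w_s$ is symmetric about the ray $\theta=\gamma$, and $w_s(r_2,\gamma)=2u(r_2,\gamma)>0$. Let $\Omega$ be its nodal domain containing $(r_2,\gamma)$.
For $0<r<1$ and $s\leq\theta\leq\pi$, both $u_\theta$ and $(v_s)_\theta$ are nonpositive, and they never vanish together.
By the Hopf lemma and Lemma~\ref{torque}, $\Omega$ is not contained in the sector $\{0<r<1,\ s<\theta<\pi\}$.
Take a path in $\Omega$ from $(r_2,\gamma)$ which leaves this sector, and fold it across $\theta=\gamma$.
Stopping it suitably, we obtain a path in $\Omega\cap\{r\geq r_0,\ \gamma\leq\theta\leq\pi\}$ which ends on $\{r=r_0\}$ or on $\{\theta=\pi\}$.

Send each point $(r,\theta)$ of this path to $(r,t)$, with $t=u^-(r,\theta)$. If $t>0$, then $w_s>0$ reads $u(r,2\gamma-\theta)>t$.
So $(r,t)\in{\mathcal T}$, $\Theta(r,t)>2\gamma-\theta$ and $\Theta(r,-t)=\theta$, which gives $h(r,t)>s$.
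If $t=0$, then $u(r,\gamma)>0$, by \eqref{strict2} when $\theta>\gamma$ and by $w_s>0$ when $\theta=\gamma$. Again $h(r,0)>s$.
The image path starts at $(r_2,0)$ and ends on the graph of $m$. This proves (b).

\smallskip
Choose $r_3<1$ larger than all values of $r$ on the path in (b). By (a), there is a path in ${\mathcal T}\cap\{h<s,\ r\leq r_3\}$ from $(r_1,0)$ to $\{r=r_3\}$.
The two paths are disjoint, but their endpoints alternate on the boundary of the Jordan region ${\mathcal T}\cap\{r\leq r_3\}$. This contradiction proves the claim.

\vskip4pt\noindent
{\bf Step V (the Pohozaev identity on the nodal domains).}
By Step IV, the curve $\Gamma=\{\theta=\Theta(r,0),\ r_0<r<1\}$ is rectifiable. It splits $B^+$ into the two Jordan domains $B^+\cap\{\pm u>0\}$. On $\Gamma$ we have $u_r=-u_\theta\Theta_r\leq0$.
The field
$$
X=(x\cdot Du)Du-\Big(\frac12|Du|^2-\frac1q|u|^q\Big)x
$$
satisfies $\dv X=\frac2q|u|^q$ and is tangent to $\{x_2=0\}$. Along a curve with unit normal $\nu$ on which $u=0$, we have $X\cdot\nu=\frac12|Du|^2\,x\cdot\nu$.
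The divergence theorem gives
$$
\frac4q\int_{B^+}(u^\pm)^q=\int_0^\pi(b^\pm)^2\,d\theta\pm\int_\Gamma r\,|u_r|\,|Du| .
$$
By \eqref{arc} we conclude that $\int_B(u^+)^q>\int_B(u^-)^q$, which contradicts \eqref{less}.
Hence $w\equiv0$, that is, $u\circ\sigma=-u$. By \eqref{strict2}, $u>0$ in $H$.

\vskip4pt\noindent
{\bf Step VI (uniqueness).}
We adapt to the half-disk an idea of {\sc Lin} \cite{Lin}. Suppose that $u_1\neq u_2$ are oriented minimizers. Both are odd and positive in $H$. Let $z=u_1-u_2$.
If $\Omega$ is a component of $H\cap\{z>0\}$, the strict convexity of $f$ on $(0,\infty)$ gives $Q_{u_1}(z\chi_\Omega)<0$, and the same holds for $\sigma\Omega$.
As the Morse index is two, $H\cap\{z>0\}$ has at most one component. The same is true of $H\cap\{z<0\}$.

On $\partial H$ put $g=|Du_1|^2-|Du_2|^2$. Away from the corners, $g$ has the sign of the inner normal derivative of $z$.
It changes sign at most once along $\partial H\cap\{x_2>0\}$. Indeed, given three points with alternating signs, the middle one could be joined to its mirror image in $x_2$ within a nodal domain of $z$.
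This path would separate the other two points, which lie on the boundary of a single nodal domain.

Since $\int_Hu_1^q=\int_Hu_2^q$, the Pohozaev identities in $H$ for dilations and translations give
$$
\int_{\partial H}g\,x\cdot\nu=0,\qquad\int_{\partial H}g\,\nu_1=0 .
$$
The first says that $g$ has zero mean on the circular part of $\partial H$, where $g\not\equiv0$ by Lemma~\ref{cauchy} and (Z).
So the change of sign occurs on the circular part, at an angle $\theta_0\in(0,\pi/2)$.
The function $(x\cdot\nu)\cos\theta_0-\nu_1$ equals $\cos\theta_0-\cos\theta$ on the circular part and $1$ on the flat part.
Its product with $g$ has one sign and is not identically zero, yet its integral vanishes. This contradiction shows that $u_1=u_2$. \qed

\end{document}
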